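\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\IE}{\mathbb{E}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Transience under weak disorder]{Transience of random walks in weakly
  disordered environments in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We study nearest neighbor walks on $\IZ^d$, $d\ge3$, in i.i.d.\
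  uniformly elliptic cookie environments with exchangeable stacks.
  This class contains the classical random walks in random
  environment. Such walks are conjectured to be always transient, so
  that the transition between recurrence and transience found in
  dimension one should be absent. Even for weak disorder, the known
  proofs need extra structure, such as reflection symmetry or a large
  enough mean drift. We prove transience for all sufficiently weak
  disorder, with no assumption on symmetry or drift. The main estimate
  says that the stationary measure on a large torus is nearly flat
  outside a family of small holes. Its proof combines an energy
  identity for non-reversible chains with Talagrand's convex distance
  inequality, and involves no comparison with Brownian motion.
\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Model description}
Let $\mathcal E=\{\pm e_1,\dots,\pm e_d\}$. A \emph{cookie} is a
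probability vector on $\mathcal E$. An environment $\omega$ places a
stack of cookies $\omega_x(1),\omega_x(2),\dots$ at every site
$x\in\IZ^d$. On its $i$-th visit to $x$ the excited random walk (ERW)
$X$ steps to $x+e$ with probability $\omega_x(i,e)$. The environment
is random, and its law $\IP$ is subject to three assumptions.
\begin{itemize}
\item[(IID)] (Independence) Different sites carry independent stacks
  with a common law.
\item[(UEL)] (Uniform ellipticity) For some $\kappa>0$, almost surely
  $\omega_x(i,e)\ge\kappa$ for all $x,i,e$.
\item[(EX)] (Exchangeability) The sequence $(\omega_0(i))_{i\in\IN}$ is
  exchangeable.
\end{itemize}
We write $P_{\omega,x}$ for the \emph{quenched} law of the walk started
at $x$, and $P_x=\IE P_{\omega,x}$ for its \emph{averaged} law.

The basic example is that of constant stacks, $\omega_x(i)=p_x$ for all
$i$. Then $X$ is the random walk in the random environment (RWRE)
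$p=(p_x)_{x\in\IZ^d}$, a Markov chain whose law we denote by $P_{p,x}$.
The general case reduces to this one. By de Finetti's theorem the limit
\[p_x:=\lim_{n\to\infty}\frac1n\sum_{i=1}^n\omega_x(i)\]
exists almost surely. Given $p$, the successive jumps from the sites
are independent, and those from $x$ have law $p_x$. Hence
$P_x=\IE P_{p,x}$, where the vectors $p_x$ are i.i.d.\ and
$p_x(e)\ge\kappa$. We measure the disorder by the following condition.
\begin{itemize}
\item[(WD$_\sigma$)] (Weak disorder)
  $\IE\max_{e\in\mathcal E}|p_0(e)-\IE p_0(e)|\le\sigma$.
\end{itemize}
It allows both small perturbations at every site and rare strong
impurities.

\subsection{Recurrence and transience}
In dimension one an ERW with boundedly many cookies per site is
recurrent exactly when the expected total drift $\delta$ of a stack
lies in $[-1,1]$, see \cite{KZ08}. The critical case $|\delta|=1$ was
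analyzed by Dolgopyat and Kosygina \cite{DK15}. In higher dimensions
transience is known when all cookies push in a common direction
\cite{BW03,Z06}, and for several balanced models (see \cite{PQ26,Q26}
and the references there). The survey \cite{KZ13} treats ERW and RWRE
in one framework.

Is there a recurrent phase at all when $d\ge3$? This is open already
for constant stacks, where the question goes back to Kalikow \cite{K81}
and the answer is believed to be no. An RWRE in dimension $d\ge3$ is
known to be transient if
\begin{enumerate}[(i)]
\item the environment is balanced (see \cite[Theorem 3.3.22]{Ze04});
\item $p_0$ has a Dirichlet law \cite{Sa11};
\item a ballisticity criterion holds. For perturbations of size
  $\varepsilon$ of the simple random walk it suffices that the mean
  drift be at least $\varepsilon^{5/2-\epsilon'}$ if $d=3$, or
  $\varepsilon^{3-\epsilon'}$ if $d\ge4$ \cite{Sz03}; see also
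  \cite{RS19};
\item the disorder is weak and its law is symmetric.
\end{enumerate}
The last case was initiated by Bricmont and Kupiainen \cite{BK91} for
isotropic laws, and developed in \cite{SZ06,BZ07,BB15}. These papers
describe the large scale behavior of the walk in detail. The result
closest to ours is the following.

\begin{theorem}[Baur and Bolthausen \cite{BB15}]\label{old}
  Let $d\ge3$. There is $\varepsilon>0$ with the following property. If
  $|p_0(e)-1/(2d)|\le\varepsilon$ almost surely for all $e$, and the law
  of $p_0$ is invariant under the reflection in each coordinate
  hyperplane, then the RWRE is transient.
\end{theorem}

The symmetry guarantees that no drift appears at any scale. It cannot
be replaced for this purpose by a condition on $\IE p_0$, since the
velocity and the mean drift need not vanish together \cite{BSZ03}. The
recent proofs of the directional zero--one law and of the ballisticity
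conjecture \cite{O1,O2} do not decide the question either, as they do
not exclude recurrence. To the best of our knowledge, weakly disordered
walks with no symmetry and with very small or zero velocity have
remained out of reach. Our main result covers them.

\begin{theorem}\label{main}
  For every $d\ge3$ and $\kappa>0$ there is $\sigma>0$ such that under
  \textup{(IID)}, \textup{(UEL)}, \textup{(EX)} and
  \textup{(WD$_\sigma$)} the walk is transient: $P_0$-a.s.\ it visits
  each site finitely often. Moreover, for $\IP$-a.e.\ $p$ and all $x$
  with $|x|$ large enough,
  \begin{equation}\label{hit}
    P_{p,x}(X\text{ ever visits }0)\le|x|^{-1/6}.
  \end{equation}
\end{theorem}

\begin{remark}
  The theorem settles Kalikow's question for weak disorder only. It does
  not apply to stacks with boundedly many cookies, as in \cite{DK15},
  since these are in general not exchangeable. It gives no limit law,
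  and the exponent in \eqref{hit} is not meant to be optimal.
\end{remark}

\subsection{Stationary measures on tori}
Let $\IT_L=(\IZ/L\IZ)^d$, $L\ge3$. Distances and diameters refer to the
maximum norm $|\cdot|$, and $B(x,s)=\{y:|y-x|\le s\}$. \emph{Edges} and
\emph{connected} sets refer to nearest neighbors. Two sites are
\emph{$*$-adjacent} if their distance is $1$.

An environment $p=(p_x)_{x\in\IT_L}$ with entries at least $\kappa$
defines an irreducible kernel $\Pi(x,x+e)=p_x(e)$. Its stationary
measure $q>0$ is determined up to a constant factor by the
\emph{balance equations}
\begin{equation}\label{bal}
  q(y)=\sum_xq(x)\Pi(x,y),\qquad y\in\IT_L.
\end{equation}
For $\rho\ge1$ we call $p$ \emph{$\rho$-regular} if $q$ can be
normalized so that every $*$-connected component of
\[\{x:\ q(x)\notin[1/\rho,\rho]\}\]
has diameter at most $\rho$. We then use such a normalization, call
these components \emph{holes}, and call all other sites \emph{good}. A
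$\rho$-regular environment is $\rho'$-regular for every $\rho'\ge\rho$.

\begin{theorem}\label{reg}
  For every $d\ge3$ and $\kappa,\eta,\beta>0$ there is $\sigma>0$ with
  the following property. If the vectors $p_x$ are i.i.d., have entries
  at least $\kappa$ and satisfy \textup{(WD$_\sigma$)}, then for all
  $L\ge3$
  \begin{equation}\label{HL}
    \IP\big((p_x)_{x\in\IT_L}\text{ is $L^\eta$-regular}\big)\ge1-L^{-\beta}.
  \end{equation}
\end{theorem}

The proof is an induction on $L$ which never identifies an effective
drift or diffusivity. This is why no symmetry is needed. Several of its
ingredients have antecedents. Estimating a non-reversible chain by the
Dirichlet form of its stationary measure is classical, see \cite{GL14}.
Bounding fluctuations by a squared gradient of a Green function is the
basis of quantitative homogenization \cite{GO11}. Bad boxes are replaced
by good ones in \cite{SZ06,BZ07}, and we do this by the resampling
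scheme of Moser and Tardos \cite{MT10}.

\subsection{Organization of the paper}
Section~\ref{two} derives Theorem~\ref{main} from Theorem~\ref{reg}.
Section~\ref{three} reduces Theorem~\ref{reg} to a self-improvement
property, Proposition~\ref{self}, which is established in
Section~\ref{four}. The three lemmas used along the way are proved in
the Appendix.

\section{Connection with stationary measures}\label{two}

For a function $f$ on $\IT_L$ let $\|\nabla f\|_2$ and
$\|\nabla f\|_\infty$ be the $\ell^2$ and $\ell^\infty$ norms of its
increments along edges. Let $\osc_Vf=\max_Vf-\min_Vf$, and let
$\partial V$ be the set of sites outside $V$ with a neighbor in $V$. We
say that $f$ obeys the \emph{maximum principle outside $D$} if
$\min_{\partial V}f\le f\le\max_{\partial V}f$ on every proper subset
$V$ of $\IT_L$ which is disjoint from $D$.

We shall use two standard facts. The first is the Sobolev inequality.
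For $d\ge3$ there is $C_S=C_S(d)$ such that for every $f:\IT_L\to\IR$
with median $m$ and every $s>0$,
\begin{equation}\label{sob}
  s^2\,\big(\#\{|f-m|\ge s\}\big)^{1/3}\le C_S\|\nabla f\|_2^2 .
\end{equation}
Indeed, the isoperimetric inequality in the grid \cite{BL91} gives
$\|f-m\|_{2d/(d-2)}^2\le C_S\|\nabla f\|_2^2$, and $(d-2)/d\ge1/3$.
This is the only place where we need $d\ge3$.

The second is the Markov chain tree theorem \cite[Section 4.4]{LP16}.
It represents $q(x)$ as a sum, over spanning trees directed to $x$, of
products of $L^d-1$ transition probabilities. Hence, for suitable
normalizations,
\begin{equation}\label{tree}
  \lambda^{-1}\le \frac{p'_x(e)}{p_x(e)}\le\lambda\ \text{ for all }x,e
  \quad\Longrightarrow\quad
  \lambda^{-L^d}\le \frac{q'}{q}\le\lambda^{L^d}.
\end{equation}

\emph{Convention.} In all lemmas, environments have entries at least
$\kappa$, and $\rho_0\le\rho\le L/100$. Here $\rho_0=\rho_0(d,\kappa)$
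is a large constant. The exponent $K=K(d)\ge1$ is also a large
constant, the same in Lemmas~\ref{dip}, \ref{ratio} and \ref{local}.

By \eqref{bal}, $q(y)\ge\kappa q(x)$ for neighbors $x,y$. If $p$ is
$\rho$-regular, every site is within distance $\rho+1$ of a good one, so
\begin{equation}\label{crude}
  |\ln q|\le\rho^2\quad\text{on }\IT_L.
\end{equation}
For distinct $u,u'\in\IT_L$ let $\psi_{u,u'}$ be a solution of
\begin{equation}\label{poisson}
  \psi-\Pi\psi=\frac{\I_u}{q(u)}-\frac{\I_{u'}}{q(u')}.
\end{equation}
It exists because the right-hand side has $q$-mean zero.

\begin{lemma}[Decay of dipoles]\label{dip}
  Let $p$ be $\rho$-regular, $R\ge\rho^K$, and let $m$ be a median of
  $\psi=\psi_{u,u'}$. Let $O$ be the set of sites at distance at least
  $R/2$ from both $u$ and $u'$. Then
  \[\max_O|\psi-m|\le R^{-1/4}\quad\text{and}\quad
    \sum_{\text{edges }\{x,y\}\subset O}(\psi(x)-\psi(y))^2\le R^{-1/5}.\]
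\end{lemma}

We now show how Theorem~\ref{reg} yields our main result.

\begin{proof}[Proof of Theorem~\ref{main}]
  It suffices to prove \eqref{hit}, since an irreducible chain which
  satisfies it is transient. Take $\sigma$ from Theorem~\ref{reg} with
  $\eta=1/(100dK)$ and $\beta=2$. For $R\in\IN$ let $L=8R^2+1$,
  $\rho=L^\eta$, and identify $B(0,4R^2)$ with $\IT_L$. By the
  Borel--Cantelli lemma, for a.e.\ $p$ the resulting environment on
  $\IT_L$ is $\rho$-regular for all large $R$.

  Fix such an $R$ and let $\tau$ be the first time at which $|X|=R^2$.
  Let $|y|=R$, let $u\in B(0,\rho+1)$ be good, and put $u'=4R^2e_1$. By
  \eqref{poisson}, optional stopping and Lemma~\ref{dip},
  \[E_{p,y}\sum_{n<\tau}\I_{\{X_n=u\}}
    =q(u)\big(\psi_{u,u'}(y)-E_{p,y}\psi_{u,u'}(X_\tau)\big)\le2\rho R^{-1/4}.\]
  A path from $y$ to $0$ contains a connected piece of diameter larger
  than $\rho$ inside $B(0,\rho+1)$. It therefore visits a good site of
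  this ball. Thus for large $R$,
  \[P_{p,y}(X\text{ visits $0$ before }\tau)\le(2\rho+3)^d\cdot2\rho R^{-1/4}
    \le R^{-1/5}.\]
  Apply this with $R=|x|^{2^k}$, $k\ge0$, and use the strong Markov
  property. The left-hand side of \eqref{hit} is then at most
  $\sum_{k\ge0}|x|^{-2^k/5}\le|x|^{-1/6}$ for large $|x|$.
\end{proof}

\section{Proof of Theorem~\ref{reg}}\label{three}

We need two more lemmas. The first compares the stationary measure with
any measure which fails to be stationary only on a small set.

\begin{lemma}[Energy of a ratio]\label{ratio}
  Let $p$ be $\rho$-regular. Let $\tilde q>0$ satisfy the balance
  equation \eqref{bal} at every $y\notin D$, and put
  $g=\ln(\tilde q/q)$. Then $g$ obeys the maximum principle outside $D$.
  If $\|\nabla g\|_\infty\le\Lambda$, where $\Lambda\ge1$, then
  \[\|\nabla g\|_2^2\le\rho^K\Lambda^2\,\#D.\]
\end{lemma}

The second says that, on the regular event, the shape of $q$ near two
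sites is essentially a function of the environment near these sites.
The sites may be arbitrarily far apart.

\begin{lemma}[Locality]\label{local}
  Let the $p_x$, $x\in\IT_L$, be independent. Let $z,z'\in\IT_L$,
  $R\ge\rho^K$, and $U=B(z,4\rho)\cup B(z',4\rho)$. Let
  $F=\Psi(\ln q|_U)$, where $\Psi:\IR^U\to\IR$ satisfies
  $|\Psi(f)-\Psi(f')|\le\osc_U(f-f')$. Then there is a function
  $\hat F$ of $(p_x)_{x\in B(z,R)\cup B(z',R)}$ such that
  \[\IP\big(p\text{ is $\rho$-regular},\ |F-\hat F|>1/10\big)\le\exp(-R^{1/6}).\]
\end{lemma}

In proving Theorem~\ref{reg} we may decrease $\eta$ and increase
$\beta$. So we assume that
\[\eta\le\frac1{100dK},\qquad \beta\ge2dA+2,\qquad\text{where }A:=\frac{5d}\eta,\]
and we set
\[r=\lfloor L^{1/A}\rfloor,\qquad\rho=r^\eta.\]
The \emph{boxes} are the $L^d$ translates of $\{0,\dots,r-1\}^d$ in
$\IT_L$. Gluing the opposite faces of a box turns the environment in it
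into an environment on $\IT_r$. Define the events
\begin{align*}
  \cN&=\{\text{the environment of every box is $\rho$-regular on }\IT_r\},\\
  \cW&=\{p\text{ is $2\rho^4$-regular on }\IT_L\},\qquad
  \cS=\{p\text{ is $\rho^4$-regular on }\IT_L\}.
\end{align*}

\begin{proposition}[Self-improvement]\label{self}
  Let $\gamma>0$ and let $L$ be large enough, depending on
  $d,\kappa,\eta,\gamma$ only. For every i.i.d.\ environment with
  entries at least $\kappa$,
  \[\IP(\cN\cap\cW)\ge1-1/r\quad\Longrightarrow\quad
    \IP\big((\cN\cap\cW)\setminus\cS\big)\le L^{-\gamma}.\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{reg}]
  Put $J=\lceil A\beta\rceil+1$ and $\gamma=dJ+d+\beta+1$. We prove
  \eqref{HL} by induction on $L$, simultaneously for all laws allowed in
  the theorem. Let $L_1=L_1(d,\kappa,\eta,\beta)$ be so large that
  Proposition~\ref{self} and the elementary inequalities below hold for
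  $L>L_1$. We choose $\sigma$ after $L_1$.

  \emph{Initial scales.} Let $3\le L\le L_1$. With probability at least
  $1-L^d\sqrt\sigma$ we have $|p_x(e)-\IE p_0(e)|\le\sqrt\sigma$ for all
  $x\in\IT_L$ and all $e$. The homogeneous environment $\IE p_0$ has a
  constant stationary measure. By \eqref{tree} with
  $\lambda=1+\sqrt\sigma/\kappa$, there are then no holes if $\sigma$ is
  small. So \eqref{HL} holds for all $L\le L_1$ once $\sigma$ is small
  enough. From now on $L>L_1$, and \eqref{HL} is known at scale $r$.

  \emph{Interpolation.} Let $n=\lceil2L^d/\kappa\rceil$ and
  \[p^i_x=(1-i/n)\,\IE p_0+(i/n)\,p_x,\qquad0\le i\le n.\]
  Each $p^i$ satisfies the hypotheses of the theorem. Let
  $\cN_i,\cW_i,\cS_i$ be the events above for $p^i$. Call a box
  \emph{defective} if, for some $i$, the environment $p^i$ in this box
  is not $\rho$-regular. Then $\cN_*:=\bigcap_i\cN_i$ is the event that
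  no box is defective. By the induction hypothesis and the choice of
  $\beta$,
  \begin{equation}\label{def}
    \sum_{\text{boxes}}\IP(\text{the box is defective})\le(n+1)L^dr^{-\beta}
    \le\frac1{2r}.
  \end{equation}
  The event $\cS_0$ is certain. Also $\cS_i\subset\cW_{i+1}$, by
  \eqref{tree} with $\lambda=1+1/(n\kappa)$. We claim that
  \begin{equation}\label{interp}
    \IP(\cN_*\setminus\cS_i)\le iL^{-\gamma},\qquad0\le i\le n.
  \end{equation}
  Indeed, if this holds for $i$, then
  \[\IP(\cN_{i+1}\cap\cW_{i+1})\ge\IP(\cN_*\cap\cS_i)\ge1-\frac1{2r}-iL^{-\gamma}
    \ge1-\frac1r.\]
  Proposition~\ref{self}, applied to $p^{i+1}$, then gives
  \eqref{interp} for $i+1$. Note that $p^n=p$ and $\cS_n=\cS$.

  \emph{Repair of defective boxes.} Give each site an infinite sequence
  of independent copies of $p_x$, the first being $p_x$ itself. As long
  as there is a defective box, take the first one in a fixed order and
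  replace all its variables by their next copies.

  Prescribe the sequence of boxes used in the first $k$ steps. This
  determines which copies are in use at each step. The copies which make
  a box defective are discarded immediately, so the $k$ events that the
  prescribed boxes are defective at their turns are independent. By
  \eqref{def}, the procedure makes $J$ or more steps with probability at
  most $r^{-J}$.

  Otherwise it stops at an environment $p'\in\cN_*$. For each of the at
  most $JL^{dJ}$ possible sequences of boxes, the copies in use at the
  end form an environment with the law of $p$. Hence \eqref{interp}
  shows that, outside an event of probability at most
  \[r^{-J}+JL^{dJ}\cdot nL^{-\gamma}\le L^{-\beta},\]
  there is a $\rho^4$-regular $p'$ which differs from $p$ in at most $J$
  boxes.

  \emph{Effect of the repair.} It remains to show that such a $p$ is
  $L^\eta$-regular. Its stationary measure $q$ satisfies the balance
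  equations of $p'$ outside a set of at most $J(r+2)^d$ sites. Let $q'$
  be the stationary measure of $p'$, and normalize $q$ so that
  $g=\ln(q/q')$ has median $0$. We have
  $\|\nabla g\|_\infty\le2\ln(1/\kappa)$. Lemma~\ref{ratio}, applied to
  $p'$ with $\rho^4$ in place of $\rho$, gives
  $\|\nabla g\|_2^2\le r^{d+1}$. By \eqref{sob}, the set
  $Z=\{|g|\ge1\}$ has at most $C_S^3r^{3d+3}\le r^{4d+1}$ elements.

  Outside $Z$ and the holes of $p'$ we have
  $q\in[(e\rho^4)^{-1},e\rho^4]$. A self-avoiding $*$-path in the union
  of $Z$ and these holes stays in one hole between its visits to $Z$. So
  its endpoints are within distance $(\#Z+1)(\rho^4+2)\le r^{5d}$. Thus
  $p$ is $r^{5d}$-regular, and $r^{5d}\le L^\eta$.
\end{proof}

\section{Proof of Proposition~\ref{self}}\label{four}

\noindent\emph{Informal discussion.}
On $\cN$ each box has a regular stationary measure of its own. We want
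$q$ to be close to a multiple of this measure near every site. By
Lemma~\ref{ratio} this holds near a given site, but only up to a
failure probability which is a fixed power of $r$. Lemma~\ref{local}
shows that failures are essentially local events. They are therefore
isolated, and the maximum principle removes them. A second use of
Lemma~\ref{local} shows that the multiples at distant sites are
comparable.

\medskip

Throughout the proof $L$ is large, and
\[t=\lfloor r^{1/(10d)}\rfloor,\qquad R=r^{1/(20d)}.\]
Since $R\ge\rho^{5K}$, Lemma~\ref{local} applies on $\IT_L$ with
$2\rho^4$ in place of $\rho$, and on $\IT_r$ with $\rho$. The
\emph{near field} of a pair $(u,u')$ is the set $B(u,R)\cup B(u',R)$.

\subsection{Comparison near a given site}
Let $q^\circ$ be the stationary measure of the box $\{0,\dots,r-1\}^d$,
regarded as $\IT_r$. The restriction of $q$ to the box satisfies the
balance equations of $\IT_r$, except at the at most $2dr^{d-1}$ sites on
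the faces. On $\cN\cap\cW$ the function $g=\ln(q/q^\circ)$ satisfies
$\|\nabla g\|_\infty\le\rho^9$ by \eqref{crude}. So Lemma~\ref{ratio}
gives
\[\|\nabla g\|_2^2\le2d\rho^{K+18}r^{d-1}\le r^{d-9/10}\quad\text{on }\cN\cap\cW.\]
At least $r^d/2$ sites $y$ have $B(y,2t)$ inside the box. By averaging,
one of them, say $y_0$, satisfies
\[\IE\Big[\I_{\cN\cap\cW}\sum_{\text{edges }\{u,u'\}\subset B(y_0,t)}(g(u)-g(u'))^2\Big]
  \le2(2t+1)^dr^{-9/10}.\]
The square of $\osc_{B(y_0,t)}g$ is at most $2dt$ times this sum.

For $x\in\IT_L$ let $q^x$ be the stationary measure of the box
$x-y_0+\{0,\dots,r-1\}^d$, and let $g^x=\ln(q/q^x)$. Markov's inequality
and translation invariance give, for every $x$,
\begin{equation}\label{typ}
  \IP\big(\cN\cap\cW\cap\{\osc_{B(x,t)}g^x>1/10\}\big)\le r^{-1/2}.
\end{equation}

\subsection{Comparison near all sites}
For $x\in\IT_L$ and distinct $u,u'\in B(x,t)$ put
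\[F=\ln q(u)-\ln q(u'),\qquad F^x=\ln q^x(u)-\ln q^x(u').\]
Lemma~\ref{local} provides functions $\hat F$ and $\hat F^x$ of the
environment in the near field of $(u,u')$. On $\cN\cap\cW$, outside an
event of probability $2\exp(-R^{1/6})$,
\begin{equation}\label{close}
  |F-\hat F|\le1/10\quad\text{and}\quad|F^x-\hat F^x|\le1/10.
\end{equation}
Call the pair \emph{$x$-exceptional} if $|\hat F-\hat F^x|>3/10$. This
event depends only on the environment in the near field. Since
$F-F^x=g^x(u)-g^x(u')$, its probability is at most
\[\IP\big((\cN\cap\cW)^c\big)+2\exp(-R^{1/6})+r^{-1/2}\le2r^{-1/2},\]
by \eqref{typ}, \eqref{close} and the hypothesis of the proposition.

Let $I$ be a fixed integer. By independence, the probability that there
are $I$ $x$-exceptional pairs with disjoint near fields is at most
\[\big((2t+1)^{2d}\cdot2r^{-1/2}\big)^I\le r^{-I/4}.\]
Choose $I=I(d,\eta,\gamma)$ so that $L^dr^{-I/4}\le L^{-\gamma}/4$.
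Removing from $\cN\cap\cW$ an event of probability at most
$L^{-\gamma}/2$, we may assume that no $x$ has such a family, and that
\eqref{close} holds for all $x,u,u'$.

Fix $x$ and take a maximal family of $x$-exceptional pairs with disjoint
near fields. The balls of radius $2R$ around the fewer than $2I$ sites
in these pairs meet at most $2I(4R+1)$ of the spheres $\{y:|y-x|=s\}$,
$s\in\IN$. So some sphere with $t/2\le s\le t$ misses all of these
balls. By maximality no pair on this sphere is $x$-exceptional. By
\eqref{close}, the oscillation of $g^x$ on it is at most $1/2$. The
maximum principle of Lemma~\ref{ratio} extends this bound to the inside
of the sphere. Hence there are numbers $c_x>0$ such that
\begin{equation}\label{harn}
  \tfrac12\,c_xq^x\le q\le2c_xq^x\quad\text{on }B(x,t/2),\qquad x\in\IT_L.
\end{equation}

\subsection{Comparison of the constants}
Define a local level of $q$ by
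\[\ell(u)=\max_\Gamma\,\min_{y\in\Gamma}\,\ln q(y),\]
where $\Gamma$ runs over the connected subsets of $B(u,4\rho)$ of
diameter larger than $\rho$. Let $u\in B(x,t/4)$. Every such $\Gamma$
contains a site which is good for $q^x$. By Lemma~\ref{shell}, some such
$\Gamma$ consists of good sites only. So \eqref{harn} implies
\begin{equation}\label{lev}
  |\ell(u)-\ln c_x|\le\ln(2\rho),\qquad u\in B(x,t/4).
\end{equation}

For $u,v\in\IT_L$ let $G_{u,v}=\ell(u)-\ell(u+v)$. The level $\ell$ is
monotone in $\ln q$ and commutes with the addition of constants. Hence
Lemma~\ref{local} applies to $G_{u,v}$. It provides a function
$\hat G_{u,v}$ of the environment in the near field of $(u,u+v)$.

We have $\sum_uG_{u,v}=0$, and $|G_{u,v}|\le8\rho^8$ on $\cW$ by
\eqref{crude}. So on $\cW$ at least a fraction $1/(1+8\rho^8)$ of all
$u$ satisfy $G_{u,v}\le1$. By translation invariance and
Lemma~\ref{local}, for all $u,v$,
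\[\IP(\hat G_{u,v}\le11/10)\ge\frac{\IP(\cW)}{1+8\rho^8}-\exp(-R^{1/6})
  \ge\rho^{-10}\ge r^{-1/30}.\]

Fix $x$ and $v$. Choose sites $u\in B(x,t/4)$ one at a time so that the
near fields of the pairs $(u,u+v)$ are disjoint. Each choice excludes at
most $3(4R+1)^d$ sites, so we obtain at least $r^{1/21}$ of them. With
probability at least $1-\exp(-r^{1/70})$, one of them has
$\hat G_{u,v}\le11/10$.

Remove a further event of probability at most $L^{-\gamma}/2$. We may
then assume that such a $u$ exists for all $x,v$, and that
$|G_{u,v}-\hat G_{u,v}|\le1/10$ for all $u,v$. Applying \eqref{lev} at
$x$ and at $x+v$, we get
\[c_x\le4e^{6/5}\rho^2c_{x+v}\le14\rho^2c_{x+v}\qquad\text{for all }x,v\in\IT_L.\]

Normalize $q$ so that $c_0=1$. By \eqref{harn}, every site of $B(x,t/2)$
which is good for $q^x$ has $q\in[\rho^{-4},\rho^4]$. Suppose that
$\{q\notin[\rho^{-4},\rho^4]\}$ had a $*$-connected component of diameter
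larger than $\rho$. It would contain a $*$-path from some $x$ to
distance more than $\rho$, lying inside $B(x,\rho+1)$. This path would
lie in one hole of $q^x$, which is impossible on $\cN$. Thus $\cS$
occurs, and Proposition~\ref{self} is proved.\qed

\appendix
\section{Proofs of Lemmas~\ref{dip}, \ref{ratio} and \ref{local}}

Here $C$ depends only on $d$ and may change from line to line. Since
$\rho\ge\rho_0$, factors depending on $d$ and $\kappa$ are absorbed into
powers of $\rho$. The exponent $K$ is chosen last. We begin with three
facts about a $\rho$-regular environment.

\begin{lemma}\label{shell}
  Let $\Gamma\ni x$ be connected with $\diam\Gamma\le\rho$. There are a
  set $V\supset\Gamma$ and a connected set $S$ of good sites such that
  $\partial V\subset S$, $V\cup S\subset B(x,4\rho)$, and
  $\diam S\ge\diam\Gamma+2$. In particular, $B(x,4\rho)$ contains a
  connected set of good sites of diameter larger than $\rho$.
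\end{lemma}

\begin{proof}
  Let $\Gamma'$ be the union of $\Gamma$ and all holes within distance
  $1$ of $\Gamma$. It is $*$-connected and lies in $B(x,2\rho+1)$, so we
  may view it as a subset of $\IZ^d$. Let $V$ be the complement of the
  infinite connected component of $\IZ^d\setminus\Gamma'$. Let $S$ be the
  set of sites of this component which are $*$-adjacent to $\Gamma'$.

  For a finite $*$-connected set $\Gamma'$, the set $S$ defined in this
  way is connected \cite[Lemma 2.23]{Ke86}; see also \cite{Ti13}. Its
  sites are good, since any hole $*$-adjacent to $\Gamma'$ is part of
  $\Gamma'$. The other properties are immediate. For the last claim take
  for $\Gamma$ a segment of diameter $\lfloor\rho\rfloor$.
\end{proof}

\begin{lemma}\label{energy}
  Let $f$ obey the maximum principle outside $D$. Let $\mathcal D(f)$ be
  the sum of $(f(x)-f(y))^2$ over the edges whose endpoints are both
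  good and not in $D$. Then
  \[\|\nabla f\|_2^2\le\rho^C\big(\mathcal D(f)+\|\nabla f\|_\infty^2\,\#D\big).\]
\end{lemma}

\begin{proof}
  At most $\rho^C\#D$ edges have an endpoint within distance $4\rho$ of
  $D$. For any other edge $\{x,y\}$ apply Lemma~\ref{shell} with
  $\Gamma=\{x,y\}$. By the maximum principle $|f(x)-f(y)|\le\osc_Sf$.
  Since $S$ is connected, the square of this is at most $\rho^C$ times
  the sum of the squared increments of $f$ over the edges in $S$. Each
  edge is used in this way at most $\rho^C$ times.
\end{proof}

\begin{lemma}\label{flux}
  Let $H$ be a hole, and let $Q$ be any nearest neighbor transition
  kernel for which $q$ is stationary. Then for every $f$,
  \[\Big|\sum_{x\in H}q(x)(Qf-f)(x)\Big|\le\rho^C\osc_{H\cup\partial H}f.\]
\end{lemma}

\begin{proof}
  We may subtract a constant so that $f$ vanishes somewhere in $H$. By
  stationarity the sum equals
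  \[\sum_{x\in H,\,y\notin H}q(x)Q(x,y)f(y)-\sum_{x\notin H,\,y\in H}q(x)Q(x,y)f(y).\]
  Each sum has at most $\rho^C$ non-zero terms. In each of them $x$ is
  good or has a good neighbor, so $q(x)\le\rho/\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{dip}]
  Put $a=R^{-1/4}$, $\chi(s)=\max\{-a,\min\{a,s-m\}\}$ and
  $f=\chi\circ\psi$. Let $\Phi$ be an antiderivative of $\chi$. Since
  $0\le\chi'\le1$, for all $s_0,s_1$,
  \[\Phi(s_1)-\Phi(s_0)-\chi(s_0)(s_1-s_0)\ge\tfrac12(\chi(s_1)-\chi(s_0))^2.\]
  Take $s_0=\psi(x)$ and $s_1=\psi(y)$, multiply by $q(x)\Pi(x,y)$, and
  sum over $x,y$. The terms with $\Phi$ cancel by stationarity, and
  \eqref{poisson} gives
  \[\frac12\sum_{x,y}q(x)\Pi(x,y)(f(y)-f(x))^2\le f(u)-f(u')\le2a.\]
  For good $x$ and a neighbor $y$ we have $q(x)\Pi(x,y)\ge\kappa/\rho$.
  The function $f$ obeys the maximum principle outside $\{u,u'\}$, and
  $\|\nabla f\|_\infty^2\le4a$. Lemma~\ref{energy} therefore yields
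  \begin{equation}\label{fen}
    \|\nabla f\|_2^2\le\rho^Ca.
  \end{equation}

  Suppose that $\psi(y)\ge m+a$ for some $y\in O$. Since
  $\Pi\psi\ge\psi$ away from $u$, the connected component of
  $\{\psi\ge m+a\}$ which contains $y$ must contain $u$. So $f=a$ on at
  least $R/2$ sites. As $f$ has median $0$, \eqref{sob} and \eqref{fen}
  give $a^2(R/2)^{1/3}\le\rho^Ca$, that is, $R^{1/12}\le\rho^C$. This is
  false if $K$ is large. In the same way, using $u'$, we exclude
  $\psi(y)\le m-a$.

  Thus $|\psi-m|<a$ and $f=\psi-m$ on $O$. The second claim follows from
  \eqref{fen}, since $\rho^Ca\le R^{-1/5}$ for large $K$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{ratio}]
  Let $\Pi^*(y,x)=q(x)\Pi(x,y)/q(y)$ be the reversed kernel, for which
  $q$ is also stationary. The balance equation for $\tilde q$ at
  $y\notin D$ says that $(\Pi^*e^g)(y)=e^{g(y)}$. This gives the maximum
  principle. Since $e^s-1\ge s+s^2/(3\Lambda)$ for $|s|\le\Lambda$, it
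  also gives
  \[\frac1{3\Lambda}\sum_x\Pi^*(y,x)(g(x)-g(y))^2\le-(\Pi^*g-g)(y),\qquad y\notin D.\]

  Let $D'$ be the union of $D$ and the holes which meet $D$. Multiply
  the last inequality by $q(y)$ and sum over $y\notin D'$. Because
  $\sum_yq(y)(\Pi^*g-g)(y)=0$, we get
  \[\frac1{3\Lambda}\sum_{y\notin D'}\sum_xq(x)\Pi(x,y)(g(x)-g(y))^2
    \le\sum_{y\in D'}q(y)(\Pi^*g-g)(y).\]
  A good site of $D$ contributes at most $\rho\Lambda$ to the right-hand
  side. A hole contributes at most $\rho^C\Lambda$ by Lemma~\ref{flux}.
  Hence $\mathcal D(g)\le\rho^C\Lambda^2\#D$, and Lemma~\ref{energy}
  completes the proof.
\end{proof}

For the last proof we recall Talagrand's convex distance inequality
\cite[Theorem 4.1.1]{Ta95}. Let $\mathcal A,\mathcal A'$ be events in a
finite product of probability spaces, and let $s>0$. Suppose that for
each $p\in\mathcal A$ there is a vector $\alpha\ge0$ with
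$\|\alpha\|_2\le1/s$ and
\[\sum_{x:\,p_x\ne p'_x}\alpha_x\ge1\quad\text{for all }p'\in\mathcal A'.\]
Then $\IP(\mathcal A)\IP(\mathcal A')\le e^{-s^2/4}$. The vector
$\alpha$ may depend on $p$, but not on $p'$.

\begin{proof}[Proof of Lemma~\ref{local}]
  Write $N=B(z,R)\cup B(z',R)$. Let $p,p'$ be $\rho$-regular
  environments which agree on $N$, and let $\Delta=\{x:p_x\ne p'_x\}$.
  Denote their kernels by $\Pi,\Pi'$ and their stationary measures by
  $q,q'$, and put $w=q'/q$. For distinct $u,u'\in U$ let
  $\psi=\psi_{u,u'}$ be the solution of \eqref{poisson} for $p$. Since
  $q'$ is stationary for $\Pi'$,
  \begin{equation}\label{twoenv}
    w(u)-w(u')=\sum_xq'(x)(\psi-\Pi\psi)(x)=\sum_xq'(x)(\Pi'\psi-\Pi\psi)(x).
  \end{equation}

  Let $b_x^{u,u'}$ be the sum of the absolute increments of $\psi$ over
  the edges in $B(x,\rho+1)$. Only sites of $\Delta$ contribute to the
  last sum in \eqref{twoenv}. A site $x\in\Delta$ which is good for $p'$
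  contributes at most $\rho\,b^{u,u'}_x$ in absolute value. Now let $H$
  be a hole of $p'$ which contains a site $x\in\Delta$. Then $H$
  contains neither $u$ nor $u'$, so $\Pi\psi=\psi$ on $H$. By
  Lemma~\ref{flux} for $p'$, the total contribution of $H$ is at most
  $\rho^Cb_x^{u,u'}$ in absolute value. Consequently,
  \begin{equation}\label{oscw}
    \osc_Uw\le\frac1{40\rho^2}\sum_{x\in\Delta}\alpha_x,\qquad\text{where}\quad
    \alpha_x:=\rho^C\sum_{u\ne u'\in U}b_x^{u,u'},\quad x\notin N.
  \end{equation}
  The vector $\alpha$ depends on $p$ only. All edges which enter its
  definition are at distance at least $R/2$ from $U$. So
  Lemma~\ref{dip} and the Cauchy--Schwarz inequality give, for large $K$,
  \[\|\alpha\|_2\le\rho^CR^{-1/10}\le R^{-1/11}.\]

  By Lemma~\ref{shell}, $U$ contains a connected set of diameter larger
  than $\rho$ whose sites are good for $p'$. One of these sites is also
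  good for $p$, and there $w\ge\rho^{-2}$. If
  $\sum_{x\in\Delta}\alpha_x<1$, then \eqref{oscw} gives
  $\osc_U\ln w\le\ln(41/39)<1/10$. We have shown that
  \begin{equation}\label{sep}
    |F(p)-F(p')|>1/10\quad\Longrightarrow\quad\sum_{x\in\Delta}\alpha_x\ge1.
  \end{equation}

  Now condition on the environment in $N$. The remaining variables are
  still independent. Let $\mathcal G$ be the event of $\rho$-regularity.
  Let $\hat F$ be the smallest median of $F$ under the conditional law
  given $\mathcal G$, and put $\hat F=0$ if $\mathcal G$ has probability
  zero. Set
  \[\mathcal A=\mathcal G\cap\{F>\hat F+1/10\},\qquad
    \mathcal A'=\mathcal G\cap\{F\le\hat F\}.\]
  By the definition of a median, $\mathcal A'$ is at least as likely as
  $\mathcal A$. By \eqref{sep} and Talagrand's inequality with
  $s=R^{1/11}$, the probability of $\mathcal A$ is at most
  $\exp(-R^{2/11}/8)$. The same bound holds for
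  $\mathcal G\cap\{F<\hat F-1/10\}$. The sum of the two bounds is at most
  $\exp(-R^{1/6})$, and it remains to average over the environment in
  $N$.
\end{proof}

\end{document}
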